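\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Lie}{{\mathcal L}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lb}{{\underline L}}
\newcommand{\Rc}{{\mathring R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Localized energy estimates on black strings]
{Localized energy estimates for linearized gravity on black strings
below the Gregory--Laflamme length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Long Schwarzschild black strings are unstable. We show that, for every
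length below the critical one, the solutions of the linearized Einstein
equations which vary along the string decay. No symmetry is assumed. In
space-time dimension at least six we prove a localized energy estimate,
valid up to the horizon, with a finite loss of derivatives. In dimension
five, where trapping is stable, we obtain logarithmic decay in the mean.
The same results hold for toroidal black branes.
\end{abstract}

\maketitle

\section{Introduction}

A localized energy estimate bounds the time integral of the energy in a
fixed region by a norm of the initial data. For black holes it is the usual
step between excluding growing modes and proving that perturbations decay.

Such estimates go back to Morawetz \cite{M}, who obtained them from a radial
multiplier. On the Schwarzschild space-time the multiplier has to change
sign at the photon sphere; see, e.g., \cite{DR}, \cite{MMTT}. Laul and
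Metcalfe \cite{LM}, and independently Schlue \cite{Schlue}, proved the
estimate for scalar waves in every dimension. The multiplier of \cite{LM} is
assembled region by region, and a lower order term with the wrong sign is
absorbed into the terms that the multiplier controls. For gravitational
perturbations in dimension at most six see \cite{HKW}, and for Maxwell
fields see \cite{Martini}.

Black strings and branes are the products of a Schwarzschild space-time with
a circle or a flat torus. They are set aside in \cite{LM}, and they behave
quite differently. Gregory and Laflamme \cite{GL} found numerically that a
string is unstable beyond a critical length. Proofs of instability for
sufficiently long strings are given in \cite{HW}, \cite{PW}, \cite{C}.
Shorter strings are expected to be stable. The evidence for this concerns
individual modes: see the partly numerical study \cite{Kudoh} and, in
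spherical symmetry, the last appendix of \cite{C}. To our knowledge no decay
estimate for general gravitational perturbations was known, for any length
or in any dimension. For scalar waves on the five-dimensional string,
Benomio \cite{B} showed that stable trapping prevents uniform decay at any
rate better than logarithmic.

In this article we prove decay in the whole range below the critical length.
Let $n\ge3$ and $p\ge1$, normalize the Schwarzschild radius to be $1$, and
consider $\M\times\T^p$ with the metric
\[
g=-f\,dt^2+f^{-1}dr^2+r^2g_{\S^{n-1}}+|dy|^2,\qquad f=1-r^{2-n},\quad r>1.
\]
We write $x=\int dr/f$, $v=t+x$ and $\kappa=f'(1)/2=(n-2)/2$.

Let $h$ be a smooth solution of $\delta\!\Ric(h)=0$. Its average over $\T^p$
consists of massless fields on $\M$, which are the subject of the works
cited above. We assume that this average is zero. The gauge can then be
fixed without solving any equation. For the Fourier component
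$e^{ik\cdot y}$, let $\partial_z$ be the unit vector in the direction of $k$
and set
\begin{equation}\label{Pi}
\Pi h=h+\Lie_Xg,\qquad X_z=-\frac{h_{zz}}{2i|k|},\quad
X_a=-\frac{h_{az}+\nabla_aX_z}{i|k|}\quad(a\perp\partial_z).
\end{equation}
This is the only $X$ for which $(\Pi h)(\partial_z,\cdot)=0$, so
$\hat h=\Pi h$ is gauge invariant. The $zz$ and $az$ components of the
equations say that $\hat h$ is trace free and divergence free. Hence
\begin{equation}\label{P}
P\hat h:=\Box\hat h+2\Rc\hat h=0,\qquad \tr\hat h=0,\qquad \dv\hat h=0,
\end{equation}
where $(\Rc h)_{ab}=R_{acbd}h^{cd}$.

To define the critical length, let $\M_E=\R^2\times\S^{n-1}$ carry the smooth
Riemannian metric $f\,d\tau^2+f^{-1}dr^2+r^2g_{\S^{n-1}}$. Let $\mu_*$ be the
least nonnegative number such that
\begin{equation}\label{mustar}
\int_{\M_E}|\nabla h|^2-2\la\Rc h,h\ra+\mu_*|h|^2\ge0
\end{equation}
for all $\tau$-independent symmetric tensors $h\in C_c^\infty$. Thus $-\mu_*$
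is the lowest static eigenvalue of the Lichnerowicz operator, the negative
mode of \cite{GPY}; see also \cite{KS}, \cite{Delay}. Its eigentensor gives a
stationary solution of \eqref{P} with $|k|^2=\mu_*$. The length
$L_*=2\pi/\sqrt{\mu_*}$ at which such a solution first appears is the
Gregory--Laflamme length \cite{Reall}. Numerically the eigentensor is
spherically symmetric and $\sqrt{\mu_*}\approx0.88,\,1.27,\,1.58$ for
$n=3,4,5$, though we use neither fact. Our hypothesis is
\begin{equation}\label{short}
|k|^2>\mu_*\quad\text{for every nonzero frequency $k$ of $\T^p$}.
\end{equation}
For a string this says exactly that the circle is shorter than $L_*$.

The localized energy norm and the norm of the data are
\[
\|\hat h\|_{LE^m_R}^2=\sum_{i\le m}\int_0^\infty\!\!\int_{\{1<r<R\}}
|\nabla^i\hat h|^2\,d\mathrm{vol}_g,\qquad
D_J=\|\hat h(0)\|_{H^{J+1}}+\|\partial_t\hat h(0)\|_{H^J}.
\]
Pointwise norms are taken in a stationary frame which is regular on the
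future horizon.

\begin{theorem}\label{thm1}
Let $n\ge4$ and assume \eqref{short}. For every $R\ge2$ and $m\ge0$ there is
a $J$ with the following property. If $h$ is as above and the Cauchy data of
$\hat h$ at $t=0$ are supported in $K_R=\{1+R^{-1}\le r\le R\}$, then
\begin{equation}\label{LE}
\|\hat h\|_{LE^m_R}\lesssim D_J.
\end{equation}
In particular, $\hat h$ and all of its derivatives tend to zero as
$v\to\infty$, uniformly for $1\le r\le R$.
\end{theorem}

For $n=3$ the scalar analog of \eqref{LE} is ruled out by the quasimodes of
\cite{B}. We have the following substitute.

\begin{theorem}\label{thm2}
Let $n=3$, with the other hypotheses unchanged. Then
$\|\hat h(t)\|_{H^m(K_R)}$ is $O(D_J)$ and tends to zero as $t\to\infty$.
Moreover, for $s\ge0$ and $T\ge2$,
\[
\frac1T\int_0^T\|\hat h(t)\|_{H^m(K_R)}^2\,dt\lesssim(\log T)^{-2s}D_{J+s}^2 .
\]
\end{theorem}

The constants and $J$ may depend on $n$, $R$, $m$ and the torus, and the last
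constant on $s$. We have not tried to minimize $J$, and we do not treat data
whose support reaches the horizon or infinity.

Two difficulties are absent from the scalar Schwarzschild problem. First,
null geodesics with momentum along the torus project to timelike geodesics of
$\M$. Their circular orbits fill the region outside of the photon sphere, so
the multiplier has to depend on the frequencies, as in \cite{DRS}. For
$n\ge4$ all of these orbits are unstable, and each frequency sees at most one
potential barrier. Second, \eqref{P} is a coupled system which is symmetric
only for an indefinite inner product. Our multiplier, like that of \cite{LM}, is piecewise: we
build it separately on each side of the barrier and absorb the
couplings, which have no sign. The price is a power of the frequency.

The boundary terms left by the multiplier are fluxes. Section 2 shows that
these are definite for solutions of \eqref{P}. At the horizon this is a
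quantitative form of the fact that the flux is the square of the shear
\cite{HW}; estimating a solution by its flux is in the spirit of \cite{SR}.
The multipliers are chosen in Section 3. Section 4 justifies the Fourier
transform in time by showing that \eqref{short} makes the canonical energy of
\cite{HW} positive. For its kinetic part this is due to \cite{PW}.

\section{The radial equation and its flux}

We decompose tensors by the frequency $k\ne0$ and by the eigenvalue
$\lambda\ge0$ of $-\sum\Lie_\Omega^2$, where $\Omega$ ranges over the standard
rotation fields. In this section and the next, the time dependence is
$e^{-i\omega t}$ with $\Im\omega\ge0$. We set
\[
\mu=|k|^2,\qquad \Lambda=(1+|\omega|^2+\mu+\lambda)^{1/2}.
\]
At each $r$ the tensor lies in a finite dimensional space, on which an angular
derivative has norm $O(1+\sqrt\lambda)$. We use $|\cdot|$ and
$\la\cdot,\cdot\ra$ for the positive $L^2(\S^{n-1})$ structure on components,
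and $\la\cdot,\cdot\ra_g$ for the indefinite Hermitian product induced by $g$.
Both are linear in the second argument. Constants are independent of
$(\omega,k,\lambda)$ unless these are said to be fixed, and $J$ may grow from
line to line.

In the coordinates $(v,r)$ let $L=\partial_v+\frac f2\partial_r$ and
$\Lb=\partial_r$, and let $e_A$ be an orthonormal frame of
$\S^{n-1}\times\T^p$. Then $g(L,\Lb)=1$, the frame is parallel along $\Lb$,
and for $e_A$ tangent to the sphere
\[
\nabla_LL=\tfrac{f'}2L,\quad \nabla_L\Lb=-\tfrac{f'}2\Lb,\quad
\nabla_AL=\tfrac f{2r}e_A,\quad \nabla_A\Lb=\tfrac1re_A .
\]
The \emph{weight} of a component is the number of its arguments equal to
$\Lb$ minus the number equal to $L$. We denote the components of weight $j$ by
$e^{-i\omega v}h_j(r)$. On these, $\nabla_L$ acts as $L+jf'/2$. A component of
$\nabla_Ah$ involves components of higher weight only with a factor $f$.
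Therefore
\begin{equation}\label{null}
(Ph)_j=fh_j''+\Bigl(-2i\omega+(j+1)f'+\frac{n-1}rf\Bigr)h_j'
-\Bigl(\mu+\frac\lambda{r^2}\Bigr)h_j+(\mathcal Ah)_j .
\end{equation}
Here $\mathcal A(r)$ is holomorphic and $O(\Lambda)$ near $[1,R]$, and
$(\mathcal A(1)h)_j$ involves only weights $\le j$. Similarly, if $e$ is a
frame vector and $h(\Lb,e)$ has weight $j$, then at $r=1$
\begin{equation}\label{div}
(\dv h)(e)=(j\kappa-i\omega)h(\Lb,e)+h(L,e)'
+O(\Lambda)(\text{components of weight}<j).
\end{equation}
Formula \eqref{null} also holds for $\Box$ on functions and one-forms, and
\eqref{div} holds for one-forms with $e$ omitted.

A solution is called \emph{ingoing} if the $h_j$ are holomorphic at $r=1$. In
the recursion for the Taylor coefficients, the coefficient of order $m$ is
multiplied by $2m(\kappa(m+j)-i\omega)$. For real $\omega\neq0$ there is thus
exactly one ingoing solution with a given value at $r=1$. If
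$|\omega|\ge\varepsilon$, this factor is $\gtrsim_\varepsilon m^2$ in modulus,
and induction gives
\begin{equation}\label{taylor}
|\partial_r^mh(1)|\le m!\,(C_\varepsilon\Lambda^2)^m|h(1)|.
\end{equation}

Away from the horizon we use the components in the static frame,
\[
u_j=r^{(n-1)/2}(f/2)^{j/2}e^{-i\omega x}h_j .
\]
Let $B$ be multiplication by the weight. Since $g$ pairs weight $j$ with
weight $-j$, the operator $iB$ is $g$-symmetric. We have
$\nabla_t=\partial_t+f'B/2$, and so
\begin{equation}\label{ode}
u_{xx}+\Bigl(\omega+\frac i2f'B\Bigr)^2u-f\Bigl(\mu+\frac\lambda{r^2}\Bigr)u
+\frac f{r^2}\mathcal Su=F,
\end{equation}
where $F$ consists of the static components of $fr^{(n-1)/2}Ph$. The operator
$\mathcal S(r)$ collects the remaining angular terms and the bounded
potentials. It is $g$-symmetric, independent of $\omega$, and
$O(1+\sqrt\lambda)$ on $(1,\infty)$. The flux $W=\Im\la u,u_x\ra_g$ then
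satisfies
\begin{equation}\label{Wx}
W_x=\Im\la u,F\ra_g-\Im\omega\,\la u,(2\Re\omega+if'B)u\ra_g .
\end{equation}

Let $\xi=\sqrt{\omega^2-\mu}$, with $\Im\xi>0$ when $\Im\omega>0$, extended
continuously to the real axis. For fixed frequencies the homogeneous equation
reads $u_{xx}+(\xi^2+\mu r^{2-n})u=O(r^{-2})u$. If $\xi\ne0$, the usual
Liouville--Green iteration gives for each vector $u_\infty$ a solution
\[
u=\exp\Bigl(i\int^x\sqrt{\xi^2+\mu r^{2-n}}\,dx\Bigr)(u_\infty+o(1)).
\]
We call these \emph{outgoing}. They form a space which is holomorphic in
$\omega$ for $\Im\omega>0$ and continuous up to real $\omega\ne\pm\sqrt\mu$.
When $\Im\xi>0$ they are the solutions that decay.

We say that $h$ is \emph{admissible} if it is ingoing and outgoing, $\tr h=0$,
$h(\partial_z,\cdot)=0$, and $Ph$ and $\dv h$ are supported in $K_R$. For real
$\omega$ the flux is then a constant $W_H$ to the left of $K_R$ and a constant
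$W_\infty$ to the right.

\medskip
\noindent{\bf\em The flux at the horizon:}
For real $|\omega|\ge\varepsilon$ we claim that
\begin{equation}\label{WH}
\omega W_H\le0,\qquad |h(1)|^2\lesssim_\varepsilon\Lambda^J|W_H|.
\end{equation}
Only the properties of $h$ near $r=1$ will be used.

At $r=1$, for a one-form $X$ with the same frequencies,
\[
(\Lie_Xg)(L,L)=-2(\kappa+i\omega)X_L,\qquad
(\Lie_Xg)(L,e_A)=-i\omega X_A+e_AX_L .
\]
We may therefore choose $X_L(1)$ and $X_A(1)$ so that the components of
negative weight of $\tilde h=h+\Lie_Xg$ vanish at $r=1$. Let $X$ be the ingoing
solution of $\Box X=0$ with these values. By \eqref{null}, $X_L'(1)$ does not
depend on $X_\Lb(1)$, so by \eqref{div} we can choose the latter to make
$\dv X$ vanish at $r=1$. As $\dv X$ is an ingoing scalar wave, it vanishes
identically. Since $P\Lie_Xg=\Lie_{\Box X}g$, both $\Lie_Xg$ and $\tilde h$
solve \eqref{P} near the horizon.

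This change does not affect the flux. Indeed, let $h_1$ be a divergence free
solution on an interval, and let $\chi(r)$ pass from $0$ to $1$ inside that
interval. By Green's formula, the Wronskian of $h_1$ and $\Lie_Xg$ is
\[
\int\la h_1,P\Lie_{\chi X}g\ra_g\,r^{n-1}dr
=-2\int\la\dv h_1,\Box(\chi X)\ra_g\,r^{n-1}dr=0,
\]
because $\Box(\chi X)$ has compact support. We apply this with $h_1=h$ and
with $h_1=\Lie_Xg$.

Now $W=r^{n-1}\Im\la\tilde h,\nabla_{\nabla r}\tilde h\ra_g$, and $\nabla r=L$ at
$r=1$. Only weight zero contributes there, which gives
\[
W_H=-\omega\Bigl(\sum|\tilde h_{AB}|^2+2|\tilde h_{L\Lb}|^2\Bigr)\Big|_{r=1}.
\]
Every component of positive weight has an argument $\Lb$. Thus \eqref{div},
together with \eqref{null} at $r=1$, bounds the components of weight $1$, and
then those of weight $2$, by $\Lambda^J|W_H|^{1/2}$. Finally $h=\Pi\tilde h$,
and $\Pi$ has order two, so \eqref{taylor} yields \eqref{WH}.

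\medskip
\noindent{\bf\em The flux at infinity:}
Let $e_0,e_1$ be the unit vectors in the $t$ and $r$ directions of the static
coordinates. For $r>R$ and fixed frequencies, $\dv h=0$ and
$h(\partial_z,\cdot)=0$ give
\begin{equation}\label{divfar}
i\omega\,u(e_0,\cdot)+u_x(e_1,\cdot)=O(r^{-1})u .
\end{equation}
Let $\omega$ be real. If $\xi^2<0$, then $W_\infty=0$. If $\xi^2>0$, then $\xi$
has the sign of $\omega$ and $W_\infty=\xi\la u_\infty,u_\infty\ra_g$. By
\eqref{divfar}, $u_\infty$ annihilates the unit timelike vector
$(\omega e_0+\xi e_1)/\sqrt\mu$. Passing to the rest frame of this vector, we
obtain
\begin{equation}\label{Winf}
\omega W_\infty\ge0,\qquad |\xi||u_\infty|^2\lesssim\Lambda^4|W_\infty|
\quad\text{if }\xi^2>0 .
\end{equation}

We also need the sign in the limit. Fix $k$ and $\lambda$, and suppose that
admissible solutions with frequencies $\omega\to\omega_0\in\R\setminus\{0\}$
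converge in $C^1_{loc}(r>R)$. Then the limit satisfies
\begin{equation}\label{Wlim}
\omega_0W_\infty\ge0 .
\end{equation}
This follows from the above unless $\omega_0^2=\mu$ and $\Im\omega>0$ along the
sequence. In that case we pair \eqref{ode} with $u$ and integrate over
$r>R_1$. With norms in $L^2(r>R_1,dx)$,
\[
\|u_x\|^2\le(|\xi|^2+CR_1^{-1})\|u\|^2+O(1),
\]
where $O(1)$ is a boundary term at $R_1$. As $\xi\to0$, \eqref{divfar} shows
for large $R_1$ that $\|u(e_0,\cdot)\|^2$ is at most a small multiple of
$\|u\|^2$ plus $O(1)$. Hence $\int\la u,u\ra_g\,dx\ge\frac12\|u\|^2-O(1)$. Since
$f'$ is small for $r>R_1$, integrating \eqref{Wx} gives
$\omega_0W(R_1)\ge-O(\Im\omega)$, and \eqref{Wlim} follows.

\medskip
\noindent{\bf\em Zero frequency:}
The flux gives no information at $\omega=0$. We show directly that an
admissible $h$ with $\omega=0$ and $Ph=0$ vanishes.

Let $\phi=h(L,L)$ and $w=h(L,e_A)e^A$. Let $\Delta_\perp$ and $\Ric_\perp$ refer
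to the metric $g_\perp$ of $\S^{n-1}\times\T^p$, and let $d_\S$ be the
differential along the sphere, so that $\Ric_\perp d\phi=2\kappa\,d_\S\phi$. At
$r=1$ we have $f''=-2(n-1)\kappa$, $(\Rc h)(L,L)=-(n-1)\kappa\phi$ and
$2(\Rc h)(L,e_A)=(\Ric_\perp w)_A$. The $(L,L)$ and $(L,e_A)$ components of
$Ph=0$ and the $L$ component of $\dv h=0$ become
\begin{gather*}
-2\kappa\phi'+\Delta_\perp\phi-2(n-1)\kappa\phi=0,\qquad
(\Delta_\perp+\Ric_\perp)w+2d_\S\phi=0,\\
\phi'+\dv_\perp w+(n-1)\phi=0 .
\end{gather*}
For $\tilde w=w+d\phi/(2\kappa)$ these say that
\[
\dv_\perp\tilde w=0,\qquad
\dv_\perp\Lie_{\tilde w}g_\perp=d\Delta_\perp\phi/(2\kappa).
\]
Pairing the second equation with $\tilde w$ shows that $\tilde w$ is a Killing
field. Since $k\ne0$, it vanishes. As $w(\partial_z)=0$, it follows that $\phi$
and then $w$ vanish at $r=1$.

The static components of $h$ are therefore bounded. Multiplying each argument
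$e_0$ by $i$, we obtain a bounded, exponentially decaying,
$\tau$-independent solution $h_E$ of $\nabla^a\nabla_ah_E+2\Rc h_E=0$ on
$\M_E\times\T^p$, away from the axis $r=1$. Let $\eta(r)$ vanish near the axis
and equal $1$ for large $r$. Pairing the equation with $\eta^2h_E$ and using
\eqref{mustar} gives
\[
(\mu-\mu_*)\int\eta^2|h_E|^2\le\int|\nabla\eta|^2|h_E|^2 .
\]
Here we used that $\Rc$ annihilates components with an argument along the
torus. The axis has codimension two, so logarithmic cutoffs $\eta\to1$ make
the right side tend to zero. By \eqref{short}, $h=0$.

\section{Choice of the multipliers}

For an admissible $h$ we write $S=\sup_{1\le r\le R}|h|$ and
$\|F\|=\|F\|_{L^1(dx)}$. We shall prove, for real
$\omega\notin\{0,\pm\sqrt\mu\}$, that
\begin{equation}\label{key}
S\lesssim\Lambda^J\|F\|\quad(n\ge4),\qquad
S\lesssim\Lambda^Je^{C\sqrt{\mu+\lambda}}\|F\|\quad(n=3).
\end{equation}
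The two fluxes have opposite signs, so \eqref{Wx} gives
\begin{equation}\label{flux}
\W:=|W_H|+|W_\infty|\lesssim S\|F\| .
\end{equation}

\medskip
\noindent{\bf\em Case 1:} bounded frequencies.

Fix $n\ge3$, $k$, $\lambda$ and $\omega_0\in\R$. We claim that
\begin{equation}\label{lap}
S\le C(k,\lambda,\omega_0)\|F\|\quad\text{for admissible $h$ with $\omega$ near
$\omega_0$, $\Im\omega\ge0$.}
\end{equation}
Otherwise there is a sequence with $S=1$, $\|F\|\to0$ and $\omega\to\omega_0$.
A subsequence converges in $C^1_{loc}(r>1)$ to a solution of the homogeneous
equation. Continuing the solutions of \eqref{null} along a small circle about
$r=1$, we get convergence on that circle, and hence inside it by the maximum
principle. The limit is thus ingoing, has $S=1$, and solves \eqref{P} near the
horizon. If $\omega_0\ne0$, then \eqref{WH} and \eqref{Wlim} force its flux to
vanish. Then $h(1)=0$, and so $h=0$. If $\omega_0=0$, the limit is admissible
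and vanishes by the end of Section 2. This contradiction proves \eqref{lap}.

Only finitely many $(k,\lambda)$ occur when $\Lambda$ is bounded, so
\eqref{key} holds in any such range. From now on $\Lambda$ is large, $\omega$ is
real and, until further notice, $n\ge4$.

\medskip
\noindent{\bf\em The barrier:}
For a large constant $C_0$ we write \eqref{ode} as
\begin{equation}\label{odeG}
u_{xx}+r^{-2}Gu=\mathcal Eu+F,\qquad
\|\mathcal E\|\le2C_0\Lambda r^{-2},\quad \Re\la u,\mathcal Eu\ra\ge0,
\end{equation}
where
\[
G=r^2\omega^2-f(\mu r^2+\lambda)+C_0\Lambda
=\xi^2r^2+\mu r^{4-n}+\lambda r^{2-n}-\lambda+C_0\Lambda .
\]
If $\xi^2>0$, then $G$ is convex in $\log r$. If $\xi^2<0$, then $G$ is
decreasing, because $n\ge4$. Since $G(1)>0$, the set $\{G<0\}$ is a single
interval $(r_-,r_+)$, with $r_+=\infty$ when $\xi^2<0$. If it is empty, we put
$r_-=\infty$.

Where $G\ge0$ we set $V=(G+\Lambda)/r^2$ and $e=|u_x|^2+V|u|^2$. Then
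\[
|e_x|\le b\,e+2|F|e^{1/2},\qquad b=\frac{|V_x|}V+\frac{C\Lambda}{r\sqrt{G+\Lambda}} .
\]
We use the multiplier $\exp(\mp\int b\,dx)\,u_x$, with the weight decreasing
toward the barrier. The derivative of the weight absorbs $be$, and we find
\begin{equation}\label{mult}
e(x_2)^{1/2}\le\exp\Bigl(\int b\,dx\Bigr)\Bigl(e(x_1)^{1/2}+\int|F|\,dx\Bigr),
\end{equation}
the integrals being over the interval between $x_1$ and $x_2$. The task is to
show that $\int b\,dx\lesssim\log\Lambda$. As $V$ is a rational function of $r$
of bounded degree, $\int|V_x|/V\,dx\lesssim\log(\sup V/\inf V)$.

\medskip
\noindent{\bf\em Case 2:} $|\omega|\ge\delta\Lambda$ and $1\le r\le\min(r_-,R)$.

The constant $\delta>0$ will be fixed in Case 3. By \eqref{taylor} and
\eqref{WH}, both $|h|$ for $r\le1+c\Lambda^{-2}$ and $e^{1/2}$ at
$r=1+c\Lambda^{-2}$ are $O(\Lambda^J\W^{1/2})$. We apply \eqref{mult} from this
point on. We have $\Lambda\lesssim V\lesssim\Lambda^2$, which takes care of the
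first term in $b$. For $r\le1+c$ we have $G\gtrsim\Lambda^2$. In particular
$r_-\ge1+c$, and the second term in $b$ is bounded on this part, whose length
in $x$ is $O(\log\Lambda)$.

For $1+c\le r\le R$ we use that $G$ vanishes at most to second order. With
$s=\log r$,
\[
G_{ss}-2G_s=(n-2)\bigl((n-4)\mu r^{4-n}+n\lambda r^{2-n}\bigr).
\]
If $G_s=G_{ss}=0$ at some point, then $\lambda=0$, $(n-4)\mu=0$ and $\xi=0$. This
means that $n=4$ and $G-C_0\Lambda=\omega^2$. By compactness in
$(\omega^2,\mu,\lambda)/\Lambda^2$, we conclude that
$|G|+|G_s|+|G_{ss}|\gtrsim\Lambda^2$ on $[1,R]$. The set where
$|G|\le\theta\Lambda^2$ thus has measure $O(\theta^{1/2})$. Summing over dyadic
$\theta\ge\Lambda^{-1}$ gives $\int\Lambda(G+\Lambda)^{-1/2}dr\lesssim\log\Lambda$.
Since $|h|\lesssim\Lambda^2|u|$ for $r\ge1+c\Lambda^{-2}$, we obtain
\begin{equation}\label{inner}
\sup_{1\le r\le\min(r_-,R)}|h|\lesssim\Lambda^J(\W^{1/2}+\|F\|).
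\end{equation}

\medskip
\noindent{\bf\em Case 3:} $|\omega|\le\delta\Lambda$ and $r$ near $1$.

The bound \eqref{WH} degenerates as $\omega\to0$, so we use the red-shift
instead \cite{DR}, after commuting as in \cite{Warnick}. Fix
$1<r_1<r_2<r_3<1+R^{-1}$. On $[1,r_3]$ we have $Ph=0$ and
$U:=\mu+\lambda r^{-2}\approx\Lambda^2$. Let $\zeta=h''$. Equation \eqref{null}
and its derivative give
\begin{equation}\label{lower}
\Lambda^2(|h|+|h'|)\lesssim f|\zeta'|+\Lambda|\zeta| .
\end{equation}
Differentiating once more and using \eqref{lower}, we find
\[
f\zeta''+\bigl(-2i\omega+(B+3)f'\bigr)\zeta'-U\zeta=O(f|\zeta'|+\Lambda|\zeta|).
\]
We pair this with $\zeta'-\beta\zeta$, take real parts, and integrate over
$(1,r_2)$. The boundary term at $r=1$ is $U|\zeta|^2/2$, which has the favorable
sign. Since $B+\frac52\ge\frac12$, the result is
\begin{multline*}
\int(1+\beta f)|\zeta'|^2+\beta\Lambda^2|\zeta|^2\,dr
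\lesssim\int f|\zeta'|^2+\Lambda|\zeta||\zeta'|+\Lambda^2|\zeta|^2\,dr\\
+\beta\int(1+|\omega|)|\zeta||\zeta'|+\Lambda|\zeta|^2\,dr
+\beta\bigl(|\zeta'|^2+\Lambda^2|\zeta|^2\bigr)(r_2).
\end{multline*}
The integrals on the right are absorbed by taking $\beta$ large, then $\delta$
small, and then $\Lambda$ large. With \eqref{lower} and the equation, this
gives $\sup_{[1,r_2]}|h|\lesssim\Lambda^J(|u|+|u_x|)(r_2)$.

Next, \eqref{odeG} implies, in the sense of distributions,
\begin{equation}\label{convex}
|u|_{xx}\ge-r^{-2}G|u|-|F| .
\end{equation}
For small $\delta$ we have $G\le-c\Lambda^2$ on $[r_1,r_3]$. By comparison,
$|u|\lesssim e^{-c\Lambda}S$ near $r_2$, and the equation then bounds $u_x$ as
well. Thus
\begin{equation}\label{red}
\sup_{1\le r\le r_2}|h|\lesssim\Lambda^Je^{-c\Lambda}S .
\end{equation}

\medskip
\noindent{\bf\em Case 4:} $r\ge r_+$.

If $r_-\ge R$, then \eqref{inner} already covers $[1,R]$. We may therefore
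assume that $r_-<R$ and, in this case, that $\xi^2>0$. From $G(r_-)=0$ we get
$\lambda\ge R^{4-n}\omega^2$. Since $\mu<\omega^2$, this gives
$\lambda\approx\Lambda^2$. From $G(r_+)=G(r_-)=0$ we get
\[
\xi^2r_+^2\le\lambda,\qquad
\xi^2(r_+^2-r_-^2)\ge\lambda(r_-^{2-n}-r_+^{2-n})
\ge\lambda R^{2-n}\Bigl(1-\frac{r_-^2}{r_+^2}\Bigr),
\]
and so $|\xi|r_+\approx\Lambda$. Now $G_{ss}\ge4\xi^2r^2$, $G_s(r_+)\ge0$, and
$G-\xi^2r^2$ is decreasing. It follows that
\[
\xi^2(r-r_+)^2\le G\le\xi^2r^2,\qquad r\ge r_+ .
\]
Hence $\xi^2/\Lambda\lesssim V\lesssim\xi^2$. Substituting $r=\sigma r_+$, and
noting that $r_+\ge1+c$,
\[
\int_{r\ge r_+}b\,dx\lesssim\log\Lambda
+\int_1^\infty\frac{d\sigma}{\sigma\sqrt{(\sigma-1)^2+\Lambda^{-1}}}
\lesssim\log\Lambda .
\]
This holds however large $r_+$ is. We apply \eqref{mult} from infinity, where
$e=2\xi^2|u_\infty|^2$. The source contributes only if $r_+\le R$, and then
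$|\xi|\approx\Lambda$. By \eqref{Winf} and $|\xi|^{-1}\lesssim r_+$,
\begin{equation}\label{outer}
\sup_{r\ge r_+}|u|\lesssim\Lambda^Jr_+^{1/2}(\W^{1/2}+\|F\|).
\end{equation}

\medskip
\noindent{\bf\em Case 5:} $a\le r\le\min(r_+,R)$.

Here $a=r_-$ if $|\omega|\ge\delta\Lambda$, and $a=r_1$ otherwise. By
\eqref{convex}, $|u|_{xx}\ge-|F|$ on $(a,r_+)$. For $r$ in the stated range,
\[
|u(r)|\le|u(a)|+\frac{x(r)-x(a)}{x(r_+)-x(a)}|u(r_+)|+C\|F\| .
\]
The fraction is $O(r_+^{-1})$, which compensates for the factor $r_+^{1/2}$ in
\eqref{outer}. If $\xi^2<0$, then $u$ decays and the middle term is absent.
Together with \eqref{inner}, \eqref{red} and \eqref{outer}, this shows that
\[
S\lesssim\Lambda^Je^{-c\Lambda}S+\Lambda^J(\W^{1/2}+\|F\|).
\]
In view of \eqref{flux}, \eqref{key} is proved for $n\ge4$.

\medskip
\noindent{\bf\em The case $n=3$:}
Let $2\omega_1$ be the least nonzero value of $|k|$. If $|\omega|\le\omega_1$ and
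$\Lambda$ is large, then $\xi^2<0$ and $G<0$ on $[r_1,\infty)$, so Cases 3 and 5
apply. If $\omega^2\ge2(\mu+\lambda)$, then $G\gtrsim\Lambda^2$ on $[1,R]$, so
\eqref{inner} holds on that whole interval. In the remaining range,
$\Lambda^2\approx\mu+\lambda$. We then take $V=\omega^2+\Lambda^2f$ in the
definition of $e$. By \eqref{ode}, \eqref{mult} holds with
$b=C(1+\Lambda\sqrt f)$, whose integral over $1+c\Lambda^{-2}\le r\le R$ is
$O(\Lambda)$. Starting from the horizon as in Case 2, we get
$S\lesssim e^{C\Lambda}(\W^{1/2}+\|F\|)$. This completes the proof of
\eqref{key}.

\medskip
\noindent{\bf\em Radial derivatives:}
For $m\ge3$, we differentiate \eqref{null} $m-1$ times, pair with
$\partial_r^mh$, and integrate over $(1,r_1)$. As $j+m-\frac12>0$, this gives
$\|\partial_r^mh\|_{L^2}\lesssim\Lambda^2\|h\|_{H^{m-1}}$. By interpolation,
$\|h\|_{H^m}\lesssim\Lambda^{2m}\|h\|_{L^2}$ on $(1,r_1)$. On $(r_1,R)$ the
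equation is not degenerate. Thus \eqref{key} also holds, for a larger $J$, with
$\|h\|_{H^m(1,R)}$ on the left and $\|F\|_{H^m}$ on the right.

\section{An energy inequality and the integration in time}

To apply \eqref{key} to $\hat h$, we have to know that $\hat h$ does not grow
exponentially. We show, for all $n\ge3$, that
\begin{equation}\label{bdd}
\sup_t\|\hat h(t)\|_{H^m(K)}\lesssim_K D_J
\end{equation}
on each compact subset $K$ of $\{r>1\}$. By orthogonality it suffices to treat
one pair $(k,\lambda)$ with uniform constants. Quadratic expressions below are
summed over real and imaginary parts.

Let $(\Sigma,\gamma)$ be a slice of constant $t$, let $N=\sqrt f$, and let $\rho$
be the distance from $r=1$. Then $N=\kappa\rho+O(\rho^3)$,
$\nabla^2N=N\Ric_\gamma$ and $R_\gamma=0$. We write
\[
\hat h=-2N\alpha\,dt^2+2\vartheta\,dt+q,\qquad
A=\frac{\partial_tq-\Lie_\vartheta\gamma}{2N},\qquad \pi=A-(\tr A)\gamma .
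\]
At each time these have compact support in $\{r>1\}$. To a pair $(\alpha,q)$ we
associate the tensor $[\alpha,q]=2N\alpha\,d\tau^2+q$ on $\M_E\times\T^p$. The
linearized Einstein tensor $\mathcal G$ and scalar curvature of this Riemannian
manifold satisfy
\begin{equation}\label{static}
\begin{gathered}
\mathcal G[\alpha,q]_{\tau\tau}=-\tfrac12N^2\delta R_\gamma(q),\qquad
N\mathcal G[\alpha,0]=-\mathcal T\alpha,\\
\delta R[\alpha,q]=\delta R_\gamma(q)-\tfrac2N\bigl(\Delta_\gamma\alpha
-\dv(q\nabla N)+\tfrac12\la d\tr q,dN\ra\bigr),
\end{gathered}
\end{equation}
where $\mathcal T\alpha=\nabla^2\alpha-\alpha\Ric_\gamma-(\Delta_\gamma\alpha)\gamma$
is the formal adjoint of $\delta R_\gamma$. The linearized constraint and
evolution equations are
\begin{equation}\label{adm}
\delta R_\gamma(q)=0,\qquad\dv\pi=0,\qquad
\partial_t\pi=-N\mathcal G[\alpha,q]\big|_\Sigma .
\end{equation}

For $\tau$-independent $H^1$ tensors on $\M_E\times\T^p$, let
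\[
I(h)=\int_\Sigma\Bigl(|\nabla h|^2-2\la\Rc h,h\ra
-2|\dv h-\tfrac12d\tr h|^2-\tfrac12|d\tr h|^2\Bigr)N .
\]
This is $2\int\la h,\mathcal Gh\ra N$ when there are no boundary terms, and it
is invariant under $h\mapsto h+\Lie_Xg$ for $X\in H^2$. By \eqref{static},
$I([\alpha,q])=I(q)$ when $\delta R_\gamma(q)=0$. By \eqref{adm},
\[
\frac d{dt}I([\alpha,q])=-4\int_\Sigma\la\partial_t\pi,2NA+\Lie_\vartheta\gamma\ra
=-4\frac d{dt}\int_\Sigma\la\pi,A\ra N .
\]
Thus $E=I(q)+4\int\la\pi,A\ra N$ is conserved, and $E\lesssim D_0^2$. We show
that each of its two terms is coercive.

\medskip
\noindent{\bf\em The potential energy:}
Since $\mu>0$, there is an exponentially decaying $\alpha_0$ with
$\delta R[\alpha_0,q]=0$ and $\partial_\rho\alpha_0=0$ at $\rho=0$. The tensor
$[\alpha_0,q]$ is singular at the axis, and we correct this by moving the axis.
Let
\[
Y=-\kappa^{-1}\alpha_0|_{\rho=0},\qquad
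Z=\chi(\rho)(Y\partial_\rho-\rho\nabla_\perp Y),\qquad q_0=\Lie_Z\gamma,
\]
where $\chi=1$ near $0$ and $\chi$ is supported to the left of the support of
$q$. Then $q_0=O(\rho)$ and $\alpha_0+ZN=O(\rho^2)$. Hence
\[
h_1=[\alpha_0,q]+\Lie_Zg=[\alpha_0+ZN,\,q+q_0]
\]
is $O(\rho)$ and has bounded gradient near the axis. The equation
$\delta R(h_1)=\dv(\dv h_1-d\tr h_1)=0$ therefore holds weakly across the axis.

Using $\mu>0$ again, we solve $-\nabla^a\nabla_aX=\dv h_1-\frac12d\tr h_1$ in
$H^2$ and put $h_2=h_1+\Lie_Xg$. Then $\dv h_2=\frac12d\tr h_2$. Now
$\delta R(h_2)=0$ says that $\tr h_2$ is harmonic, so it vanishes. Since $q$ and
$q_0$ satisfy the first constraint and have disjoint supports, \eqref{mustar}
gives
\[
I(q)+I(q_0)=I(h_1)=I(h_2)\ge(\mu-\mu_*)\int_\Sigma|h_2|^2N .
\]

It remains to see that $I(q_0)\le0$. As $[ZN,q_0]$ is pure gauge,
$N\mathcal Gq_0=\mathcal T(ZN)$. We integrate by parts, using
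$\delta R_\gamma(q_0)=0$ and the fact that $q_0=0$ at $\rho=0$:
\[
I(q_0)=2\int_\Sigma\la q_0,\mathcal T(ZN)\ra
=2\kappa\int_{\rho=0}Y\,(\dv q_0-d\tr q_0)(\partial_\rho).
\]
At $\rho=0$ the last factor is
$-\partial_\rho\tr_\perp q_0=-2\bigl((n-1)\kappa-\Delta_\perp\bigr)Y$. So
$I(q_0)\le0$, and
\begin{equation}\label{pot}
I(q)\ge(\mu-\mu_*)\int_\Sigma|h_2|^2N .
\end{equation}

\medskip
\noindent{\bf\em The kinetic energy:}
Let $\psi$ be the decaying solution of $\Delta_\gamma\psi=-\tr A$ with $\psi=0$
at $\rho=0$. Then $A_1=A+\nabla^2\psi-\psi\Ric_\gamma$ is trace free, and it
equals $\pi+\mathcal T\psi$, which is divergence free. For any divergence free
symmetric $\sigma$,
\[
N\la\sigma,\nabla^2\psi-\psi\Ric_\gamma\ra
=\dv(N\sigma\nabla\psi-\psi\,\sigma\nabla N).
\]
Both $N$ and $\psi$ vanish at $\rho=0$. Taking $\sigma=\pi$ and $\sigma=A_1$, we
obtain
\begin{equation}\label{kin}
\int_\Sigma\la\pi,A\ra N=\int_\Sigma|A_1|^2N .
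\end{equation}

\medskip
\noindent{\em Proof of \eqref{bdd}:}
By \eqref{short}, \eqref{pot} and \eqref{kin}, $h_2$ and $A_1$ are $O(D_0)$ in
$L^2_{loc}$. The restriction of $h_2$ to $\Sigma$ differs from $q$ by a Lie
derivative of $\gamma$, and $q(\partial_z,\cdot)=0$. So $q$ is recovered from
$h_2$ by formula \eqref{Pi} on $\Sigma$. Next, $(A_1)_{zz}=-\mu\psi$ controls
$\psi$, and hence $A$. Then $A(\partial_z,\cdot)=-i|k|\vartheta/(2N)$ controls
$\vartheta$, and $\tr\hat h=0$ controls $\alpha$. Thus $\hat h(t)$ is $O(D_0)$ in
$H^{-2}_{loc}$. The same argument applies to each $\partial_t^i\hat h$. As the
spatial part of $P$ is elliptic for $r>1$, \eqref{bdd} follows.

\medskip
\noindent{\em Proof of Theorem \ref{thm1}:}
Let $\chi(t)$ be smooth, with $\chi=0$ for $t\le0$ and $\chi=1$ for $t\ge1$. We
enlarge $R$ so that $\hat h$ is supported in $K_R$ for $0\le t\le1$. On this
time interval the standard energy estimates suffice. For fixed $(k,\lambda)$,
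let
\[
h_\omega=\int e^{i\omega t}\chi\hat h\,dt .
\]
By \eqref{bdd}, this is holomorphic in $\Im\omega>0$. Both $P(\chi\hat h)$ and
$\dv(\chi\hat h)$ are supported in $[0,1]\times K_R$, and the source $F_\omega$
in \eqref{ode} is entire in $\omega$.

We check that $h_\omega$ is admissible. The solution $\hat h$ extends smoothly to
the future horizon and grows at most exponentially there and in $L^2(r>R)$. For
large $\Im\omega$, it follows that $h_\omega$ is square integrable at infinity and
that its components $h_j$ are bounded at $r=1$. The exponents of \eqref{null} at
$r=1$ are $0$ and $i\omega/\kappa-j$, and the latter have negative real part. So
$h_\omega$ is ingoing and outgoing for large $\Im\omega$. Being outgoing is a
holomorphic condition on $\omega$. So is being ingoing, which means that the
solution is single valued about $r=1$ and has no negative Laurent
coefficients. Both conditions therefore hold for all $\Im\omega>0$.

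By \eqref{lap}, $h_\omega$ is locally bounded up to the real axis. At a real
$\omega\notin\{0,\pm\sqrt\mu\}$, any limit point is an admissible solution with
source $F_\omega$, and by \eqref{lap} there is only one such solution. By
dominated convergence, these limits form the Fourier transform of the tempered
distribution $\chi\hat h$. We now apply \eqref{key}, with radial derivatives,
and the Plancherel theorem:
\[
\|\chi\hat h\|_{LE^m_R}^2\lesssim\sum_{k,\lambda}\int_\R
\Lambda^{2J}\|F_\omega\|_{H^m}^2\,d\omega
\lesssim\|[P,\chi]\hat h\|_{H^{J+m}([0,1]\times K_R)}^2\lesssim D_{J+m}^2 .
\]
This is \eqref{LE}. The pointwise statement follows from the Sobolev embedding
on unit intervals in $v$.

\medskip
\noindent{\em Proof of Theorem \ref{thm2}:}
Split $\hat h=\hat h_{\le M}+\hat h_{>M}$ according to the size of
$\sqrt{\mu+\lambda}$. The preceding proof, with the second bound in \eqref{key},
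and \eqref{bdd} give
\[
\|\hat h_{\le M}\|_{LE^{m+1}_R}\lesssim e^{CM}D_J,\qquad
\sup_t\|\hat h_{>M}(t)\|_{H^m(K_R)}\lesssim M^{-s}D_{J+s}.
\]
The first part tends to zero in $H^m(K_R)$ for each $M$, and the second is
uniformly small for large $M$. Hence $\hat h(t)\to0$ in $H^m(K_R)$. The choice
$M=(\log T)/(4C)$ gives the bound on the mean.

\begin{thebibliography}{99}

\bibitem{B} G. Benomio, \emph{The stable trapping phenomenon for black strings
and black rings and its obstructions on the decay of linear waves}, Anal. PDE
\textbf{14} (2021).

\bibitem{C} S. C. Collingbourne, \emph{The Gregory--Laflamme instability of the
Schwarzschild black string exterior}, J. Math. Phys. \textbf{62} (2021).

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{The red-shift effect and
radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. \textbf{62}
(2009).

\bibitem{DRS} M. Dafermos, I. Rodnianski, and Y. Shlapentokh-Rothman,
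\emph{Decay for solutions of the wave equation on Kerr exterior spacetimes
III}, Ann. of Math. \textbf{183} (2016).

\bibitem{Delay} E. Delay, \emph{Compactly supported instability of Riemannian
Schwarzschild--Tangherlini metrics}, arXiv:2610.13507.

\bibitem{GL} R. Gregory and R. Laflamme, \emph{Black strings and $p$-branes are
unstable}, Phys. Rev. Lett. \textbf{70} (1993).

\bibitem{GPY} D. J. Gross, M. J. Perry, and L. G. Yaffe, \emph{Instability of
flat space at finite temperature}, Phys. Rev. D \textbf{25} (1982).

\bibitem{HW} S. Hollands and R. M. Wald, \emph{Stability of black holes and
black branes}, Comm. Math. Phys. \textbf{321} (2013).

\bibitem{HKW} P.-K. Hung, J. Keller, and M.-T. Wang, \emph{Linear stability of
higher dimensional Schwarzschild spacetimes: decay of master quantities},
arXiv:1809.05144.

\bibitem{KS} B. Kol and E. Sorkin, \emph{On black-brane instability in an
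arbitrary dimension}, Class. Quantum Grav. \textbf{21} (2004).

\bibitem{Kudoh} H. Kudoh, \emph{Origin of black string instability}, Phys.
Rev. D \textbf{73} (2006).

\bibitem{LM} P. Laul and J. Metcalfe, \emph{Localized energy estimates for wave
equations on high dimensional Schwarzschild space-times}, Proc. Amer. Math.
Soc. \textbf{140} (2012).

\bibitem{Martini} P. Martini, \emph{The Maxwell equations on Myers--Perry
spacetimes: the Schwarzschild--Tangherlini case}, arXiv:2612.00023.

\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru, and M. Tohaneanu,
\emph{Strichartz estimates on Schwarzschild black hole backgrounds}, Comm.
Math. Phys. \textbf{293} (2010).

\bibitem{M} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon
equation}, Proc. Roy. Soc. A \textbf{306} (1968).

\bibitem{PW} K. Prabhu and R. M. Wald, \emph{Black hole instabilities and
exponential growth}, Comm. Math. Phys. \textbf{340} (2015).

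\bibitem{Reall} H. S. Reall, \emph{Classical and thermodynamic stability of
black branes}, Phys. Rev. D \textbf{64} (2001).

\bibitem{Schlue} V. Schlue, \emph{Decay of linear waves on higher-dimensional
Schwarzschild black holes}, Anal. PDE \textbf{6} (2013).

\bibitem{SR} Y. Shlapentokh-Rothman, \emph{Quantitative mode stability for the
wave equation on the Kerr spacetime}, Ann. Henri Poincar\'e \textbf{16} (2015).

\bibitem{Warnick} C. M. Warnick, \emph{On quasinormal modes of asymptotically
anti-de Sitter black holes}, Comm. Math. Phys. \textbf{333} (2015).

\end{thebibliography}

\end{document}
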